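\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsthm,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{A two-sided Paouris inequality\\ and optimal concentration up to a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that weak moments control the fluctuations of the Euclidean norm
of a log-concave random vector $X\in\R^n$: for every $p\geq 1$,
\[
\Big(\E\big||X|-\E|X|\big|^p\Big)^{1/p}\leq
C\sup_{z\in S^{n-1}}(\E|\la z,X-\E X\ra|^p)^{1/p}.
\]
With $C\log(en)$ in place of $C$, we obtain the corresponding bound for
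every norm and every function that is $1$-Lipschitz with respect to it.
In fact we prove the optimal concentration conjecture of Lata{\l}a and
Wojtaszczyk up to one factor of $\log(en)$.
\end{abstract}

\section{Introduction}

Consider a random vector $X$ in $\R^n$ whose law $\mu$ is log-concave,
that is, has a density $e^{-V}$ with $V$ convex on the affine hull of its
support. We write $|\cdot|$ for the Euclidean norm, $B_2^n$ for its unit
ball, $\|\xi\|_p=(\E|\xi|^p)^{1/p}$, and
\[
\sigma_p(X)=\sup_{z\in S^{n-1}}\|\la z,X\ra\|_p .
\]
The letters $c,C,C_0,C_1,\dots$ stand for positive absolute constants. Our
starting point is the following known form of Paouris' inequality.

\begin{theorem}
\label{th:known}
Every log-concave random vector $X$ satisfies, for all $p\geq1$,
\[
(\E|X|^p)^{1/p}\leq \E|X|+C\sigma_p(X).
\]
\end{theorem}

With an absolute constant in front of $\E|X|$ this goes back to Paouris
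\cite{Pa}. It is the main theorem of \cite{ALLOPT}, where the version
above was recorded as open. Zhang \cite{Zh} recently proved that version,
and did so for an arbitrary norm.

Theorem~\ref{th:known} says little about how close $|X|$ is to its mean.
For an isotropic vector (centered, with identity covariance) and $p=2$, it
gives only $\Var|X|\leq C\sqrt n$. Our first result puts the mean inside
the moment.

\begin{theorem}
\label{th:norm}
Every log-concave random vector $X$ satisfies, for all $p\geq 1$,
\[
\big\|\,|X|-\E|X|\,\big\|_p\leq C\sigma_p(X-\E X).
\]
\end{theorem}

This implies Theorem~\ref{th:known} by the triangle inequality. It is the
best possible translation invariant bound, as one sees by translating $X$
far away in a suitable direction. If $X$ is isotropic and
$\sigma_p(X)\leq bp^{1/\alpha}$ for all $p\geq 1$, where
$1\leq\alpha\leq2$, it yields
\[
\PP\big(\big||X|-\sqrt n\big|\geq t\sqrt n\big)
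\leq 2\exp\big(-c\,b^{-\alpha}n^{\alpha/2}t^\alpha\big),\qquad t>0 .
\]
Gu\'edon and Milman \cite{GM} had $\min(t^{2+\alpha},t)$ in place of
$t^\alpha$. The two endpoints are known. The case $\alpha=1$ follows from
the solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture
\cite{BKL,BK}, and the case $\alpha=2$ from the logarithmic Sobolev
inequality of \cite{OAI}. Sharp bounds below the mean were found by
Brazitikos and Milman \cite{BM}.

We turn to other norms and other functions. For a centered $X$, the
centroid body $Z_p=Z_p(X)$ is the symmetric compact convex set with
support function $z\mapsto\|\la z,X\ra\|_p$.

\begin{theorem}
\label{th:CI}
Let $X\in\R^n$ be a centered log-concave random vector with law $\mu$, and
let $\beta=C\log(en)$. Then for every Borel set $A$ and every $p\geq1$,
\begin{equation}
\label{eq:CI}
\mu(A+\beta Z_p)\geq\min\big\{1/2,\ e^p\mu(A)\big\}.
\end{equation}
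Moreover, if $f$ is $1$-Lipschitz with respect to a norm $\|\cdot\|$ on
$\R^n$, then
\begin{equation}
\label{eq:Lip}
\|f(X)-\E f(X)\|_p\leq\beta\sup_{\|z\|_*\leq1}\|\la z,X\ra\|_p .
\end{equation}
\end{theorem}

Lata{\l}a and Wojtaszczyk \cite{LW} conjectured that symmetric log-concave
measures satisfy \eqref{eq:CI} with an absolute constant $\beta$. This is
an equivalent form of their infimum convolution conjecture. The best
earlier bound that we know of is $\beta\leq Cn^{5/12}$, due to Lata{\l}a
and Nayar \cite{LN}; with the KLS theorem their argument gives $Cn^{1/3}$.

The conjecture itself is not settled here. We cannot remove the logarithm
from \eqref{eq:Lip} for a general norm, even when $f=\|\cdot\|$. For
Lipschitz functions with respect to the Euclidean norm we reduce it to
$\sqrt{\log(e+n/p)}$, see the remark in Section~\ref{sec:norm}.

Both theorems will be deduced from the next one. Apart from the logarithm,
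it has the shape of Talagrand's two-level concentration for the product
exponential measure \cite{Ta}.

\begin{theorem}
\label{th:two}
Let $X\in\R^n$ be a centered log-concave random vector with law $\mu$ and
$\Cov X\leq I$. Let $p\geq1$ and
\[
\rho_p=\sqrt{p\log\big(e+\E|X|^2/p\big)}.
\]
If $A_0,A_1$ are Borel sets of $\mu$-measure at least $e^{-p}$, then
$A_0-A_1$ meets $C(Z_p+\rho_pB_2^n)$.
\end{theorem}

Here is the plan. The inequality of \cite{OAI} requires sub-Gaussian
marginals, which $\mu$ need not have. We therefore delete, greedily,
half-spaces that carry too much mass. What remains is convex, so
log-concavity is preserved. The danger is that the set of interest gets
deleted too. An inequality of Zhang prevents this, provided that the cuts
are made around the right center, and we find such a center in $CZ_p$ by
repeatedly halving the scale of the cuts. This gives Theorem~\ref{th:two}.
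For Theorem~\ref{th:norm} we expand $|x|^2$ along a Brenier map. The KLS
theorem bounds the linear term, and Theorem~\ref{th:two} is needed only
for error terms in which a logarithm is harmless. Theorem~\ref{th:CI}
follows from Theorem~\ref{th:two} by a covering argument.

Three results from preprints of 2026 are thus used without proof. They are
stated as (A), (B) and (C) below.

\section{Proof of Theorem \ref{th:two}}

Let $H(\eta|\xi)$ denote relative entropy, $I(\cdot\,;\cdot)$ mutual
information, $b(\eta)$ the barycenter of $\eta$, and $\mu_A$ the measure
$\mu$ conditioned on $A$.

\medskip

\noindent{\bf (A)} (The KLS theorem, \cite{BKL} and \cite[Theorem~1.1]{BK};
see the latter for the concurrent work of Song and Zhang.) There is
$C_0\geq1$ such that $\Var f(X)\leq C_0\|\Cov X\|_{\op}\,\E|\nabla f(X)|^2$
for every log-concave $X$ with a density and every locally Lipschitz $f$
with $\E f(X)^2<\infty$.

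\medskip

\noindent{\bf (B)} (\cite[Theorem~1.1]{OAI}.) If $\xi$ is a centered
log-concave probability with a density and
$\int e^{\la\theta,x\ra^2/a^2}d\xi\leq2$ for all $\theta\in S^{n-1}$, then
$\mathrm{Ent}_\xi(f^2)\leq Ca^2\int|\nabla f|^2d\xi$ for all smooth
compactly supported $f$. By Herbst's argument, any two sets of
$\xi$-measure at least $e^{-q}$, $q\geq1$, are then at distance at most
$Ca\sqrt q$.

\medskip

\noindent{\bf (C)} (\cite[Proposition~2.2]{Zh}.) Let $\mu$ be a compactly
supported log-concave probability and let $H(\eta|\mu)<\infty$. Fix affine
functions $v_1,\dots,v_N$ and a probability $\pi$ on $\{1,\dots,N\}$, and put
\[
R_\xi(h)=\sup\{\E v_J(Y):\ Y\sim\xi,\ J\sim\pi,\ I(J;Y)\leq h\}.
\]
Then for all $h\geq0$ and $\delta>0$,
\[
R_\eta(h+\delta)-R_\eta(\delta)\leq
\big(1+H(\eta|\mu)/\delta\big)\big(R_\mu(h)-R_\mu(0)\big).
\]

We shall also use Borell's moment comparison \cite{Bo},
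\begin{equation}
\label{eq:borell}
Z_q\subset C\,\frac qp\,Z_p\qquad(1\leq p\leq q),
\end{equation}
and the entropy inequality $\int g\,d\eta\leq H(\eta|\mu)+\log\int e^gd\mu$.
By \eqref{eq:borell} and the exponential series,
$\E\exp(cp|\la z,X\ra|)\leq e^{2p}$ whenever $\|\la z,X\ra\|_p\leq1$. Hence
\begin{equation}
\label{eq:bar}
b(\eta)\in C\big(1+H(\eta|\mu)/p\big)Z_p .
\end{equation}

In this section $X$ is always centered and log-concave with
$\Cov X\leq I$, and $m=(\E|X|^2)^{1/2}$. Call $\mu=e^{-V}dx$ {\em regular}
if $V$ is smooth and $aI\leq\nabla^2V\leq a^{-1}I$ for some $a>0$. Each of
our measures is a weak limit, with convergence of all moments, of regular
ones with the same normalization. To see this, convolve with a small
Gaussian, multiply by $e^{-\varepsilon|x|^2}$, recenter and rescale.

The first lemma is a truncated form of the construction of Stein kernels
from a spectral gap in \cite{CFP}.

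\begin{lemma}
\label{lem:stein}
Let $\mu$ be regular, $\mathcal L=\Delta-\la\nabla V,\nabla\ra$ and $T>0$.
There are a $T$-Lipschitz $C^2$ map $u:\R^n\to\R^n$ and a $1$-Lipschitz
map $w:\R^n\to\R^n$ such that $x=-\mathcal Lu(x)+w(x)$ and
\[
\int\|Du\|_{\HS}^2\,d\mu\leq C_0m^2,\qquad
\int|w|^2d\mu\leq e^{-2T/C_0}m^2 .
\]
\end{lemma}

\noindent{\bf Proof:} Apply $P_t=e^{t\mathcal L}$ to the coordinates of
the identity map, and put $w=P_T\mathrm{id}$ and
$u=\int_0^TP_t\mathrm{id}\,dt$. Since $V$ is convex, $P_t$ does not
increase Lipschitz constants. We have $\mathcal Lu=w-\mathrm{id}$, so $u$
is $C^2$ by elliptic regularity. By (A), the spectrum of $-\mathcal L$ on
centered functions lies in $[1/C_0,\infty)$. On this half-line
$\lambda^{-1}(1-e^{-\lambda T})^2\leq C_0$ and
$e^{-2\lambda T}\leq e^{-2T/C_0}$, and the spectral theorem gives both
estimates.
\qed

\medskip

Next comes a variant of the Eldan--Lehec comparison \cite{EL} between
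log-concave and Gaussian vectors.

\begin{lemma}
\label{lem:max}
Let $p\geq1$ and let $\Theta_k\subset S^{n-1}$, $1\leq k\leq N$, satisfy
$\#\Theta_k\leq e^{kp}$. Then
\[
\E\max_{k\leq N}\max_{\theta\in\Theta_k}
\frac{|\la\theta,X\ra|}{\sqrt k}\leq C_1\rho_p .
\]
\end{lemma}

\noindent{\bf Proof:} We may take $\mu$ regular. Use
Lemma~\ref{lem:stein} with $T=C_0\log(e+m^2/p)$, so that
$\E|w(X)|\leq\sqrt p$. For $\theta\in S^{n-1}$ the function
$g_\theta=\la\theta,\mathrm{id}-w\ra=-\mathcal L\la\theta,u\ra$ is
$2$-Lipschitz. Integration by parts gives, for $s\geq 0$,
\[
\int g_\theta e^{sg_\theta}d\mu
=s\int\big\la\nabla\la\theta,u\ra,\nabla g_\theta\big\ra e^{sg_\theta}d\mu
\leq2Ts\int e^{sg_\theta}d\mu .
\]
Thus $\int e^{sg_\theta}d\mu\leq e^{Ts^2}$. For $t\geq3$, the probability
that $|g_\theta(X)|>t\sqrt{kpT}$ for some $k$ and some $\theta\in\Theta_k$
is therefore at most
\[
\sum_{k\geq1}2e^{kp}e^{-t^2kp/4}\leq4e^{-t^2/8}.
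\]
The expectation in the lemma is consequently at most $C\sqrt{pT}+\sqrt p$.
\qed

\medskip

Let us now simplify the setting of Theorem~\ref{th:two}. Passing to the
span of the support, we may assume that $\mu$ has a density. Let $\tilde X$
be $X$ conditioned on a large ball, and $X'=(\tilde X-\E\tilde X)/2$. Then
$\Cov X'\leq I$, $\E|X'|^2\leq m^2$ and $Z_p(X')\subset2Z_p(X)$, while the
images of $A_0,A_1$ have probability at least $e^{-2p}$. Replacing $p$ by
$16p$ changes $Z_p$ and $\rho_p$ only by bounded factors. So for the rest
of the section we assume that
\begin{center}
$\mu$ has a density and compact support,\quad $p\geq16$,\quad
$\mu(A_0),\mu(A_1)\geq e^{-p/8}$.
\end{center}

\begin{lemma}
\label{lem:greedy}
For $\theta\in S^{n-1}$ and integers $k\geq1$ let $F(\theta,k)$ be an open
half-space. There are sets $\Theta_k\subset S^{n-1}$ with
$\#\Theta_k\leq e^{kp}$ such that the closed convex set
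\[
Q=\R^n\setminus\bigcup_{k\geq1}\bigcup_{\theta\in\Theta_k}F(\theta,k)
\]
satisfies $\mu(Q\cap F(\theta,k))\leq e^{-kp}$ for all
$\theta\in S^{n-1}$ and all $k$.
\end{lemma}

\noindent{\bf Proof:} Fix $k$. Select half-spaces $F(\theta,k)$ one at a
time, for as long as there is one that adds more than $e^{-kp}$ to the
measure of the union. This stops after at most $e^{kp}$ steps.
\qed

\medskip

We call a closed convex set $Q$ {\em $(b,r)$-narrow} if
\[
\mu\big(Q\cap\{x:\la\theta,x-b\ra>r\sqrt k\}\big)\leq e^{-kp}
\qquad(\theta\in S^{n-1},\ k=1,2,\dots).
\]
If a function $g$ satisfies $\mu(Q\cap\{g>\sqrt k\})\leq e^{-kp}$ for all
$k\geq 1$, then for $s\geq0$
\begin{equation}
\label{eq:laplace}
\int_Qe^{sg}d\mu\leq e^s+\sum_{k\geq1}e^{s\sqrt{2k}-kp}\leq e^{p+s^2/p},
\end{equation}
because $s\leq p/4+s^2/p$ and $s\sqrt{2k}\leq kp/2+s^2/p$. Combine this
with the entropy inequality and optimize in $s$. We find that every
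probability $\eta$ carried by a $(b,r)$-narrow set satisfies
\begin{equation}
\label{eq:narrowbar}
|b(\eta)-b|^2\leq4r^2\big(1+H(\eta|\mu)/p\big).
\end{equation}

To measure how far a barycenter can be moved by a limited amount of
information, put
\[
\omega_\eta(\delta)=\sup\E|b(\eta_J)-b(\eta)| .
\]
The supremum is over pairs $(J,Y)$ with $Y\sim\eta$, $J$ finitely valued
and $I(J;Y)\leq\delta$, and $\eta_J$ is the law of $Y$ given $J$. Recall
the chain rule
\begin{equation}
\label{eq:chain}
\E H(\eta_J|\xi)=H(\eta|\xi)+I(J;Y).
\end{equation}

\begin{lemma}
\label{lem:cut}
Let $H(\eta|\mu)\leq p$, $0<\delta\leq p$ and
\[
r\geq\max\{4\omega_\eta(\delta),\ 8C_1\rho_p\,p/\delta\}.
\]
Then there is a $(b(\eta),r)$-narrow set $Q$ with $\eta(Q)\geq1/2$.
\end{lemma}

\noindent{\bf Proof:} Let $b=b(\eta)$. Lemma~\ref{lem:greedy}, applied to
$F(\theta,k)=\{\la\theta,x-b\ra>r\sqrt k\}$, produces a $(b,r)$-narrow set
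$Q$. For $N\geq1$ put
\[
S_N=\{0\}\cup\{\theta/\sqrt k:\ k\leq N,\ \theta\in\Theta_k\},\qquad
g_N(x)=\max_{z\in S_N}\la z,x-b\ra .
\]
Use (C) for the affine functions $\la z,x-b\ra$, $z\in S_N$. Take for
$\pi$ the law under $\eta$ of the first maximizing index, and for $h$ its
Shannon entropy. Then $R_\eta(h+\delta)=\int g_N\,d\eta$. Since
$S_N\subset B_2^n$, we have $R_\eta(\delta)\leq\omega_\eta(\delta)$. Since
$X$ is centered, Lemma~\ref{lem:max} gives
\[
R_\mu(h)-R_\mu(0)\leq\E\max_{z\in S_N}\la z,X\ra\leq C_1\rho_p .
\]
Therefore $\int g_N\,d\eta\leq r/4+(2p/\delta)C_1\rho_p\leq r/2$. As
$g_N\geq0$, we get $\eta(g_N>r)\leq1/2$. The sets $\{g_N>r\}$ increase to
the complement of $Q$.
\qed

\medskip

The main step is to locate a sizeable part of an arbitrary set inside a
narrow set of the right width.

\begin{lemma}
\label{lem:locate}
If $\mu(A)\geq e^{-p/8}$, there are $b\in CZ_p$ and a
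$(b,C\rho_p)$-narrow set $Q$ such that $\mu(A\cap Q)\geq e^{-p/2}$.
\end{lemma}

\noindent{\bf Proof:} Put $\lambda_j=2^j$ and $r_j=C_2\,p\rho_p/\lambda_j$,
where $C_2\geq1024C_1$ is large enough. Let $j_*$ be the first $j\geq0$
with $\lambda_j>p/144$. For $0\leq j\leq j_*$ we construct a
$(b_j,r_j)$-narrow set $Q_j$, where $b_j$ is the barycenter of a measure
of entropy at most $p$ relative to $\mu$, such that
\begin{equation}
\label{eq:induction}
\mu(A\cap Q_j)\geq\exp\Big(-\frac p4-18\sum_{i<j}\lambda_i\Big).
\end{equation}
The right-hand side is at least $e^{-p/2}$ in this range of $j$. Also
$r_{j_*}\leq144C_2\rho_p$, and $b_{j_*}\in CZ_p$ by \eqref{eq:bar}. So the
case $j=j_*$ proves the lemma.

By \eqref{eq:bar} and \eqref{eq:chain},
$\omega_{\mu_A}(p)\leq C\sigma_p(X)\leq C'p$. Lemma~\ref{lem:cut} with
$\eta=\mu_A$, $\delta=p$ and $r=r_0$ thus gives $Q_0$ with
$\mu(A\cap Q_0)\geq\mu(A)/2\geq e^{-p/4}$.

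Suppose that $Q_j$ has been found and $j<j_*$. Let $S=A\cap Q_j$ and let
$\eta$ maximize
\[
\Phi(\eta)=\frac{\lambda_j}{r_j^2}\,|b(\eta)-b_j|^2-H(\eta|\mu_S)
\]
among probabilities on the support of $\mu$. A maximizer exists, since the
support is compact and $\Phi$ is weakly upper semicontinuous. Write
$h=H(\eta|\mu_S)$, so that $H(\eta|\mu)\leq h+p/2$. From
$\Phi(\eta)\geq\Phi(\mu_S)\geq0$ and \eqref{eq:narrowbar} we obtain
\[
h\leq4\lambda_j(3/2+h/p).
\]
Hence $h\leq8\lambda_j$ and $H(\eta|\mu)\leq p$. For any pair $(J,Y)$ as
in the definition of $\omega_\eta$, maximality and \eqref{eq:chain} give
\[
0\geq\E\Phi(\eta_J)-\Phi(\eta)
=\frac{\lambda_j}{r_j^2}\,\E|b(\eta_J)-b(\eta)|^2-I(J;Y).
\]
It follows that $\omega_\eta(\lambda_j/64)\leq r_j/8$. We may therefore
apply Lemma~\ref{lem:cut} with $\delta=\lambda_j/64$ and
$r=r_j/2=r_{j+1}$. With $b_{j+1}=b(\eta)$, it gives a
$(b_{j+1},r_{j+1})$-narrow set $Q_{j+1}$ such that $\eta(Q_{j+1})\geq1/2$.
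Then
\[
8\lambda_j\geq h\geq\frac12\log\frac1{\mu_S(Q_{j+1})}-\log2 .
\]
Thus $\mu_S(Q_{j+1})\geq e^{-18\lambda_j}$, which yields
\eqref{eq:induction} for $j+1$.
\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{th:two}:} Lemma~\ref{lem:locate}
provides $r=C\rho_p$, points $b_0,b_1\in CZ_p$ and $(b_i,r)$-narrow sets
$Q_i$ with $\mu(A_i\cap Q_i)\geq e^{-p/2}$, $i=0,1$. We first find one
convex set that serves both $A_0$ and $A_1$. Let $Q$ be given by
Lemma~\ref{lem:greedy} for
\[
F(\theta,k)=\big\{x:\ \la\theta,x\ra>
\max(\la\theta,b_0\ra,\la\theta,b_1\ra)+r\sqrt{2k}\big\}.
\]
Then $\mu(Q_i\setminus Q)\leq\sum_ke^{kp}e^{-2kp}\leq2e^{-p}$, and so
$\mu(A_i\cap Q)\geq e^{-p}$.

Let $d=b_1-b_0$ and $M=(2\,d\otimes d+4r^2I)^{1/2}$. We have
$|\la\theta,d\ra|+r\sqrt{2k}\leq\sqrt k\,|M\theta|$, so \eqref{eq:laplace}
applies to $g(x)=\la\theta,x-b_0\ra/|M\theta|$. Denote by $\xi$ and $A_i'$
the images of $\mu_Q$ and $A_i$ under $x\mapsto\sqrt p\,M^{-1}(x-b_0)$.
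Then $\xi$ is log-concave with a density, $\xi(A_i')\geq e^{-p}$, and
\[
\Lambda(z):=\log\int e^{\la z,x\ra}d\xi\leq2p+|z|^2\qquad(z\in\R^n).
\]

A tilt removes the term $2p$. Let $z_0$ maximize $\Lambda(z)-2|z|^2$.
Comparison with $z=0$ shows that $|z_0|^2\leq2p$, hence
$\Lambda(\pm z_0)\leq4p$. The log-concave probability
$d\xi_0=e^{\la z_0,x\ra-\Lambda(z_0)}d\xi$ has barycenter
$\nabla\Lambda(z_0)=4z_0$, and by maximality
\[
\log\int e^{\la z,x-4z_0\ra}d\xi_0
=\Lambda(z_0+z)-\Lambda(z_0)-4\la z_0,z\ra\leq2|z|^2 .
\]
After centering, $\xi_0$ thus satisfies the hypothesis of (B) with an
absolute constant $a$. By the Cauchy--Schwarz inequality,
\[
\xi_0(A_i')\geq\xi(A_i')^2e^{-\Lambda(z_0)-\Lambda(-z_0)}\geq e^{-10p}.
\]
So (B) shows that $A_0'$ and $A_1'$ are at distance at most $C\sqrt p$.
Consequently $A_0-A_1$ meets $CMB_2^n$. It remains to note that
$MB_2^n\subset2[-d,d]+2rB_2^n$ and $d\in CZ_p$.
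\qed

\section{Proof of Theorem \ref{th:norm}}
\label{sec:norm}

We begin with two standard observations, which will also serve in the next
section. First, integrating the tail shows that, for $p\geq1$,
\begin{equation}
\label{eq:tail}
\PP(|\xi|>ta)\leq2e^{-tp}\ \text{ for all }t\geq1
\quad\Longrightarrow\quad\|\xi-\E\xi\|_p\leq6a .
\end{equation}
The second turns statements about pairs of sets into couplings.

\begin{lemma}
\label{lem:strassen}
Let $U$ be a symmetric compact convex set which meets $A_0-A_1$ whenever
$\mu(A_0),\mu(A_1)\geq e^{-q}$. If $\mu(A)\geq e^{-p}$ and $0\leq p\leq q$,
there is a coupling of $X\sim\mu$ and $Y\sim\mu_A$ with
$\PP(Y-X\notin U)\leq e^{p-q}$.
\end{lemma}

\noindent{\bf Proof:} By Strassen's theorem \cite{St} it suffices to check
that $\mu_A(S)\leq\mu(S+U)+e^{p-q}$ for closed sets $S$. If
$\mu_A(S)>e^{p-q}$, then $\mu(S)\geq e^{-q}$, and so the complement of
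$S+U$ has measure less than $e^{-q}$.
\qed

\medskip

In the next lemma, the use of the Jacobian remainder in the transport
inequality together with a spectral gap follows Cordero-Erausquin \cite{CE}.

\begin{lemma}
\label{lem:square}
Let $X$ be centered, with a regular law $\mu$ and $\Cov X\leq I$. Let
$p\geq2$, $m^2=\E|X|^2$ and $s=\sigma_p(X)+\sqrt p$. If
$\mu(A)\geq e^{-p}$, then
\[
\Big|\int|x|^2d\mu_A-m^2\Big|\leq Cs(m+s).
\]
\end{lemma}

\noindent{\bf Proof:} Let $\nabla\varphi$ be the Brenier map from $\mu$ to
$\mu_A$ and let $v(x)=\nabla\varphi(x)-x$. Then
\begin{equation}
\label{eq:expand}
\int|x|^2d\mu_A-m^2=2\int\la x,v\ra\,d\mu+\int|v|^2d\mu .
\end{equation}

We start with the quadratic term. Put $\ell=\log(e+m/s)$ and $q=p+4\ell$.
The function $t\mapsto t\log(e+m^2/t)$ increases and $p\leq s^2$, so
$\rho_p\leq s\sqrt{2\ell}$. By \eqref{eq:borell},
\[
\sigma_q(X)+\rho_q\leq C\,\frac qp\,(\sigma_p(X)+\rho_p)\leq Cs\ell^{3/2}.
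\]
Theorem~\ref{th:two} and Lemma~\ref{lem:strassen} give a coupling of $X$
with $Y\sim\mu_A$ such that $\PP(|Y-X|>Cs\ell^{3/2})\leq e^{-4\ell}$. We
have $\E|Y|^{2p}\leq e^p\E|X|^{2p}$, so Theorem~\ref{th:known} gives
$(\E|Y-X|^4)^{1/4}\leq C(m+s)$. As the Brenier map is optimal,
\begin{equation}
\label{eq:W2}
\int|v|^2d\mu\leq\E|Y-X|^2\leq Cs^2\ell^3+Ce^{-2\ell}(m+s)^2\leq Cs(m+s).
\end{equation}

For the linear term we need the distributional derivative $Dv$. Its
singular part $D^sv$ is a positive semidefinite matrix measure. Its
absolutely continuous part has density $\nabla^2\varphi-I$, whose
eigenvalues we denote by $\kappa_i(x)$. The Monge--Amp\`ere equation holds
almost everywhere \cite{Mc}. Thus $\kappa_i>-1$ and, by convexity of $V$,
\[
p\geq\log\frac1{\mu(A)}=V(x+v)-V(x)-\sum_i\log(1+\kappa_i)
\geq\la\nabla V,v\ra-\sum_i\log(1+\kappa_i).
\]
Moreover $\int\la\nabla V,v\ra\,d\mu=\int e^{-V}d(\tr Dv)$. This
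integration by parts is justified by cutoffs and monotone convergence,
since $v,\nabla V\in L^2(\mu)$ and $\tr Dv+n\,dx\geq0$. Hence
\[
\int\sum_i\big(\kappa_i-\log(1+\kappa_i)\big)d\mu
+\int e^{-V}d(\tr D^sv)\leq p .
\]
Now $\kappa-\log(1+\kappa)\geq\frac14\min(\kappa^2,|\kappa|)$. Grouping the
eigenvalues larger than $1$ with the singular part, we obtain
$Dv=S\,dx+P$, where $P$ is positive semidefinite and
\[
\int\|S\|_{\HS}^2\,d\mu\leq4p,\qquad\int e^{-V}d(\tr P)\leq4p .
\]
Take $u,w$ from Lemma~\ref{lem:stein} with $T=C_0\ell$. The matrix $Du$ is
bounded and $e^{-V}Dv$ is a finite measure, so we can integrate by parts
again:
\begin{align*}
\Big|\int\la x,v\ra\,d\mu\Big|
&=\Big|\int\la Du,S\ra\,d\mu+\int e^{-V}\la Du,dP\ra+\int\la w,v\ra\,d\mu\Big|\\
&\leq2\sqrt{C_0p}\,m+4C_0\ell p+e^{-\ell}m\Big(\int|v|^2d\mu\Big)^{1/2}.
\end{align*}
Since $p\leq s^2$, $\ell\leq1+m/s$ and $e^{-\ell}m\leq s$, this is at most
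$Cs(m+s)$ by \eqref{eq:W2}. The lemma follows from \eqref{eq:expand}.
\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{th:norm}:} By \eqref{eq:borell} we may
assume $p\geq2$. We first show that if $X$ is centered, $\Cov X\leq I$ and
$a\in\R^n$, then
\begin{equation}
\label{eq:normalized}
\big\|\,|a+X|-\E|a+X|\,\big\|_p\leq Cs_p,\qquad s_p=\sigma_p(X)+\sqrt p .
\end{equation}
We may take $\mu$ regular. Let $R^2=|a|^2+m^2$ and
\[
g(x)=|a+x|^2-R^2=2\la a,x\ra+|x|^2-m^2 .
\]
Lemma~\ref{lem:square} and H\"older's inequality give
$|\int g\,d\mu_A|\leq Cs_p(R+s_p)$ whenever $\mu(A)\geq e^{-p}$. Hence each
of the two sets $\{\pm g>Cs_p(R+s_p)\}$ has measure less than $e^{-p}$.
Since $\big||a+x|-R\big|\leq\min(|g|/R,\sqrt{|g|})$, we get
\[
\PP\big(\big||a+X|-R\big|>Cs_p\big)\leq2e^{-p}.
\]
This holds for every $p\geq2$, and $s_{tp}\leq Cts_p$ for $t\geq1$. So
\eqref{eq:tail} gives \eqref{eq:normalized}.

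For a general non-constant $X$ put $\bar X=X-\E X$ and
$\sigma=\sigma_p(\bar X)$. Let $\Pi$ be the orthogonal projection onto the
span of $k=\min(n,\lceil p\rceil)$ leading eigenvectors of $\Cov X$. The
unit sphere of this span has a $\frac12$-net of at most $5^k$ points, so
\begin{equation}
\label{eq:top}
(\E|\Pi\bar X|^p)^{1/p}\leq2\cdot5^{k/p}\sigma\leq50\sigma .
\end{equation}
In particular the remaining eigenvalues, if there are any, are at most
$\gamma^2$, where $\gamma=50\sigma/\sqrt p$. Thus \eqref{eq:normalized}
applies to $X'=\gamma^{-1}(I-\Pi)\bar X$, and
$\gamma(\sigma_p(X')+\sqrt p)\leq51\sigma$. Finally $|X|$ differs from
$\gamma|\gamma^{-1}\E X+X'|$ by at most $|\Pi\bar X|$, which is controlled
by \eqref{eq:top}.
\qed

\medskip

\noindent{\bf Remark.} Let $f$ be $1$-Lipschitz for the Euclidean norm.
Apply Theorem~\ref{th:two} to $X'$ and to the level sets of
$f(\E X+\gamma\,\cdot)$. With \eqref{eq:tail} and \eqref{eq:top} this gives
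\[
\|f(X)-\E f(X)\|_p\leq C\sqrt{\log(e+n/p)}\;\sigma_p(X-\E X).
\]

\section{Proof of Theorem \ref{th:CI}}

The statement is invariant under linear maps, so we assume that $X$ is
isotropic. We have to absorb the Euclidean ball of Theorem~\ref{th:two}
into $Z_p$. This is not a matter of inclusion: for the cube, $Z_p$ contains
no ball of large radius. We use the following comparison of Bizeul and
Klartag \cite{BiK}. For completeness we derive it from (A) in the form
that we need.

\begin{lemma}
\label{lem:lower}
If $G$ is a standard Gaussian vector and $\|\cdot\|$ is a seminorm on
$\R^n$, then $\E\|G\|\leq C\sqrt{\log(en)}\,\E\|X\|$.
\end{lemma}

\noindent{\bf Proof:} By approximation let $X$ be bounded. Stochastic
localization \cite{El,LV} gives a martingale of log-concave measures
$\mu_t$, starting at $\mu$, whose barycenters $a_t$ and covariances
$\Sigma_t$ satisfy
\[
da_t=\Sigma_t\,dW_t,\qquad d\Sigma_t=\sum_iK_{i,t}\,dW_t^i-\Sigma_t^2\,dt .
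\]
Here $W$ is a Brownian motion and
$K_{i,t}=\int(x-a_t)_i\,(x-a_t)^{\otimes2}d\mu_t$. For $|\theta|=1$ put
$K=\sum_i\theta_iK_{i,t}$. Then $\sum_i|K_{i,t}\theta|^2=\|K\|_{\HS}^2$ is
the covariance under $\mu_t$ of $\la\theta,x\ra$ and
$\la K(x-a_t),x-a_t\ra$. By (A) it is at most
$2C_0^{1/2}\|\Sigma_t\|_{\op}^{3/2}\|K\|_{\HS}$. Hence
$\sum_iK_{i,t}^2\leq CI$ up to the time
$\tau=\inf\{t:\|\Sigma_t-I\|_{\op}\geq1/2\}$.

If $\tau\leq t\leq1/9$, the martingale part of $\Sigma_\tau-I$ has norm at
least $1/4$. The Chernoff bound for matrix martingales thus gives
$\PP(\tau\leq t)\leq2ne^{-c/t}$. Fix $t=c'/\log(en)$ so that this is at
most $1/6$.

Let $y_s=\int_0^s\Sigma_{r\wedge\tau}\,dW_r$. As
$\Sigma_{r\wedge\tau}\geq I/2$, It\^o's formula shows that
$\E_G\|y_s+\frac12\sqrt{t-s}\,G\|$ is a submartingale on $[0,t]$. So
$\E\|y_t\|\geq\frac12\sqrt t\,\E\|G\|$. The vector $y_t-a_{t\wedge\tau}$
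vanishes unless $\tau<t$. In that case it is, conditionally on the past at
time $\tau$, a centered Gaussian with covariance at most $\frac94tI$.
Therefore
\[
\E\|X\|\geq\E\|a_{t\wedge\tau}\|\geq
\Big(\frac12-\frac32\,\PP(\tau<t)\Big)\sqrt t\,\E\|G\|
\geq\frac{\sqrt t}4\,\E\|G\| ,
\]
as claimed.
\qed

\begin{lemma}
\label{lem:twosets}
If $p\geq1$ and $\mu(A_0),\mu(A_1)\geq e^{-p}$, then $A_0-A_1$ meets
$C_3\log(en)Z_p$.
\end{lemma}

\noindent{\bf Proof:} Let $Z_p^\circ=\{z:\|\la z,X\ra\|_p\leq1\}$. Suppose
that $S\subset Z_p^\circ$ consists of $\lceil e^p\rceil$ points at mutual
Euclidean distances at least $\varepsilon$. Sudakov's inequality and
Lemma~\ref{lem:lower} give
\[
c\,\varepsilon\sqrt p\leq\E\max_{z\in S}|\la z,G\ra|
\leq C\sqrt{\log(en)}\,\E\max_{z\in S}|\la z,X\ra|
\leq C\sqrt{\log(en)}\,(\#S)^{1/p}.
\]
Hence $Z_p^\circ$ contains a Euclidean $\varepsilon$-net $\mathcal N$ with
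$\#\mathcal N\leq e^p$ and $\varepsilon=C\sqrt{\log(en)/p}$.

By Markov's inequality, $F=\{x:\max_{z\in\mathcal N}|\la z,x\ra|\leq e^3\}$
has measure at least $1-e^{-2p}$. So $\mu(A_i\cap F)\geq e^{-2p}$, and
Theorem~\ref{th:two} yields points $x_i\in A_i\cap F$ with
\[
x_0-x_1=y+y',\qquad y\in CZ_p,\quad|y'|\leq C\sqrt{p\log(en)}.
\]
Given $z\in Z_p^\circ$, choose $z'\in\mathcal N$ with
$|z-z'|\leq\varepsilon$. Since $z-z'\in2Z_p^\circ$,
\[
\la z,x_0-x_1\ra\leq2e^3+\la z-z',y\ra+\varepsilon|y'|\leq C_3\log(en).
\]
This means that $x_0-x_1\in C_3\log(en)Z_p$.
\qed

\medskip

It remains to treat sets of measure much smaller than $e^{-p}$. We follow
E.~Milman's principle \cite{Mi} that under convexity concentration implies
isoperimetry, and use a known fact from optimal transport. Let
$\|\cdot\|$ be a strictly convex norm, and let $\nu_0,\nu_1$ be compactly
supported probabilities with bounded densities relative to $\mu$. Then the
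coupling $(Y_0,Y_1)$ minimizing $\E\|Y_0-Y_1\|^2$ is unique, and the law
$\nu_t$ of $(1-t)Y_0+tY_1$ satisfies
\begin{equation}
\label{eq:displacement}
H(\nu_t|\mu)\leq(1-t)H(\nu_0|\mu)+tH(\nu_1|\mu),\qquad0\leq t\leq1 .
\end{equation}
Uniqueness is due to Gangbo and McCann \cite{GMc}. For Lebesgue measure in
place of $\mu$, \eqref{eq:displacement} follows from the theorem of
Cordero-Erausquin, Sturm and Villani on normed spaces, in the concluding
chapter of \cite{Vi}. Adding the convex potential $V$ preserves it.

\medskip

\noindent{\bf Proof of Theorem~\ref{th:CI}:} We may assume that $A$ is
compact and $\mu(A)=e^{-q}>0$. If $q\leq3p$, Lemma~\ref{lem:twosets} shows
that the complement of $A+C_3\log(en)Z_{3p}$ has measure less than
$e^{-3p}$. Then \eqref{eq:CI} follows from \eqref{eq:borell}.

Let $q>3p$ and $U=C_3\log(en)Z_{2q}$. Choose a strictly convex norm
$\|\cdot\|$ whose unit ball lies between $U$ and $2U$. By
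Lemmas~\ref{lem:twosets} and~\ref{lem:strassen}, some coupling of $\mu_A$
and $\mu$ gives mass at least $1/2$ to $\{\|x-y\|\leq1\}$. Conditioning on
this event, we get compactly supported probabilities, bounded by $2\mu_A$
and $2\mu$, whose transport cost for $\|x-y\|^2$ is at most $1$. Their
optimal coupling gives mass at least $1/2$ to $\{\|x-y\|\leq2\}$, and
remains optimal when conditioned on this event. We have obtained
$\nu_0\leq4\mu_A$ and $\nu_1\leq4\mu$ whose optimal coupling satisfies
$\|Y_0-Y_1\|\leq2$.

Take $t=3p/q$. The measure $\nu_t$ is carried by $A+4tU$, so by
\eqref{eq:displacement}
\[
\log\frac1{\mu(A+4tU)}\leq H(\nu_t|\mu)\leq(1-t)q+\log4\leq q-p .
\]
Since $4tU\subset C\log(en)Z_p$ by \eqref{eq:borell}, this proves
\eqref{eq:CI}.

Now let $\|\cdot\|$ be any norm and let $f$ be $1$-Lipschitz for it, with
median $m_f$. The supremum in \eqref{eq:Lip} equals
$a=\max_{y\in Z_p}\|y\|$. Apply Lemma~\ref{lem:twosets}, with $tp$ in
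place of $p$, to level sets of $f$. Together with \eqref{eq:borell} it
gives
\[
\PP\big(|f(X)-m_f|>Cta\log(en)\big)\leq2e^{-tp},\qquad t\geq1 .
\]
Inequality \eqref{eq:Lip} now follows from \eqref{eq:tail}.
\qed

\medskip

\noindent{\bf Remark.} The logarithm in Theorem~\ref{th:CI} is the product
of the square roots in Lemmas~\ref{lem:max} and~\ref{lem:lower}. The first
lemma is sharp for the product exponential measure, and the second for the
cube. A proof of the full conjecture therefore cannot come from improving
these two estimates.

\end{document}
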